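# The Widom formula for ergodic operators: entanglement entropy and ballistic transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the coefficient of $L^{d-1}\log L$ in the mean entanglement entropy of free fermions for every short-range ergodic Hamiltonian, in every dimension, at almost every Fermi energy. It is given by Widom's formula, with the Fermi surface replaced by the distribution of the asymptotic velocity. Thus the area law is logarithmically enhanced exactly when transport at the Fermi energy is ballistic. For one-dimensional ergodic Schrödinger operators, including the Aubry–André model, the entropy is asymptotic to $\frac13\log L$ at almost every energy with zero Lyapunov exponent. For the Anderson model, in any dimension and at any disorder, we prove that there is no ballistic transport, so the coefficient vanishes.

## 1. The problem and previous results

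Let $P=1_{(-\infty,E)}(H)$ be the Fermi projection of a one-particle Hamiltonian $H$, and let $\chi_L$ be the cutoff to a dilated region $L\Lambda\subset\mathbb R^d$. The Rényi entanglement entropies of the ground state are
$$S_\alpha(L)=\operatorname{tr}s_\alpha(\chi_LP\chi_L),\qquad s_\alpha(t)=\frac{\log(t^\alpha+(1-t)^\alpha)}{1-\alpha},\quad \alpha>0,$$
with $s_1(t)=-t\log t-(1-t)\log(1-t)$. For which homogeneous media does $S_\alpha(L)$ grow like $L^{d-1}\log L$, and with what coefficient? Müller, Pastur and Schulte [MPS] put it as follows: how much delocalisation is needed for an enhanced area law?

The best previous results are these.

* **Translation-invariant operators.** The formula conjectured by Widom [W] and Gioev–Klich [GK] was proved by Sobolev [So] and Leschke–Sobolev–Spitzer [LSS]. The case $d=1$ goes back to Landau–Widom [LW]. Matrix symbols are treated in [BM].
* **Other exact coefficients.** These are known for one-dimensional periodic potentials (Pfirsch–Sobolev [PfS]), compactly supported potentials [MS], a constant magnetic field in $\mathbb R^3$ [PSp], and the semiclassical limit [DL, MZ].
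* **Localised ergodic operators.** The area law $\mathbb E S_1=O(L^{d-1})$ holds under strong localisation estimates [PSl, EPS, PSh1]. In the random dimer model there is a logarithmic lower bound at two critical energies [MPS].

The recent survey [PSh2] describes the ergodic case. To my knowledge, no enhanced area law was known for a quasi-periodic, non-periodic potential. For disordered metals, absence of the logarithm was predicted in [Po, PZY], but proofs required localisation.

We use the key idea of [PfS, §5.4]. There, oscillating factors in the Fermi kernel are replaced by their mean values, because the difference has a bounded primitive. This reduces the problem to the free one. In general there are no Bloch functions to average, so we average the *velocity operator*. Its difference from a long time average has a bounded primitive for the derivation $i[H,\cdot\,]$.

## 2. Results

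### Setting

Let $\mathcal H=\ell^2(\mathbb Z^d;\mathfrak h)$, with $\mathfrak h$ a separable Hilbert space. Let $\iota_x:\mathfrak h\to\mathcal H$ be the inclusion at site $x$, and write $A(x,y)=\iota_x^*A\iota_y$. Schatten (quasi-)norms are denoted by $\|\cdot\|_p$. Recall that $\|\cdot\|_q^q$ is subadditive for $q\le1$.

Let $(\theta_a)_{a\in\mathbb Z^d}$ be an ergodic measure-preserving action on $(\Omega,\mathbb P)$. Let $\mathcal M$ be the algebra of essentially bounded random operators with $A_\omega(x+a,y+a)=A_{\theta_a\omega}(x,y)$. Put
$$\tau(A)=\mathbb E\operatorname{tr}A(0,0),\qquad \|A\|_\tau=\tau(A^*A)^{1/2}.$$
Covariance gives $\|A^*\|_\tau=\|A\|_\tau$, and hence $\|BAC\|_\tau\le\|B\|\|A\|_\tau\|C\|$ on $\mathcal M$.

We assume that $H=H^*\in\mathcal M$ is **short range**:
$$\operatorname*{ess\,sup}_\omega\|H_\omega(x,0)\|_p\le C_{p,l}(1+|x|)^{-l}\qquad\text{for all }p,l>0.$$
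We take $E<0$ and write $N(E)=\tau(P)$. Two classes are covered.

* **Lattice operators** with $\dim\mathfrak h<\infty$ and rapidly decaying hopping. Subtracting a constant makes any Fermi energy negative.
* **Continuum operators** $H_c=-\Delta+U_\omega$, with $U$ uniformly bounded and $\mathbb Z^d$-ergodic, and $\mathfrak h=L^2([0,1)^d)$. For Fermi energies below $b$, take $H=\varphi(H_c)$. Here $\varphi\in C_c^\infty(\mathbb R)$ equals $\lambda-b-1$ on $[-\|U\|_\infty,b]$ and is at least $-1$ on $[b,\infty)$. The Fermi projections agree after the energy shift.

To see that $\varphi(H_c)$ is short range, let $\psi\in C_c^\infty$. The blocks of $\psi(H_c)$ are uniformly Hilbert–Schmidt [Si1] and decay rapidly in norm [GeK], so they decay rapidly in $\|\cdot\|_4$. Writing $\varphi=\varphi\psi^{l-1}$ with $\psi=1$ on $\operatorname{supp}\varphi$, Hölder's inequality gives rapid decay in $\|\cdot\|_{4/l}$.

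Let $\Lambda$ be a nonempty bounded open set with Lipschitz boundary, outer normal $n$ and surface measure $\sigma$ (counting measure if $d=1$). Put $\rho(x)=\operatorname{dist}(x,L\partial\Lambda)$. The cutoff $\chi=\chi_L=\bigoplus_x\chi(x)$ is any nonrandom orthogonal projection with $\chi(x)=1_{L\Lambda}(x)$ whenever $\rho(x)>\sqrt d$. This includes the usual lattice and continuum cutoffs.

### Asymptotic velocity

Let $X=(X_1,\dots,X_d)$ be the lattice position. Set $A(t)=e^{itH}Ae^{-itH}$ and
$$\dot X=i[H,X],\qquad V^T=\frac1T\int_0^T\dot X(t)\,dt=\frac{X(T)-X}T .$$
By Lemma 1 below, $V=\lim_{T\to\pm\infty}V^T$ exists in $\|\cdot\|_\tau$, and its components commute with each other and with $H$. Fix a closed ball $\mathbb B$ containing their joint spectrum. Put
$$\mathcal C=C_c(\mathbb R\times\mathbb B),\qquad H_\eta=(H-E)/\eta .$$

Call $E$ **regular** if the following two conditions hold.

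**(R1)** There is a finite measure $\nu_E$ on $\mathbb B$ such that, for all $b\in\mathcal C$,
$$\lim_{\eta\downarrow0}\eta^{-1}\tau\big(b(H_\eta,V)\big)=\iint b(e,v)\,de\,\nu_E(dv).$$

**(R2)** $\displaystyle\inf_{T>0}\ \limsup_{\eta\downarrow0}\ \eta^{-1}\sum_j\big\|(V_j^T-V_j)1_{[-1,1]}(H_\eta)\big\|_\tau^2=0.$

So $\nu_E$ is the density of states at $E$, resolved by asymptotic velocity. Define
$$\Sigma_E=\int_{\partial\Lambda}\int|n\cdot v|\,\nu_E(dv)\,d\sigma,\qquad I(h)=\frac1{2\pi}\int_0^1\frac{h(t)-th(1)}{t(1-t)}\,dt .$$
A **test function** is a Riemann integrable Borel function $h$ on $[0,1]$ that is Hölder continuous at $0$ and $1$, with $h(0)=0$.

### New results

**Theorem 1.**

(a) *Lebesgue-almost every $E<0$ is regular.*

(b) *If $E$ is regular and $h$ is a test function, then as $L\to\infty$*
$$\mathbb E\operatorname{tr}h(\chi_LP\chi_L)=h(1)N(E)|\Lambda|L^d+\Sigma_E\,I(h)\,L^{d-1}\log L+o(L^{d-1}\log L).\tag{1}$$

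(c) *Let $N_s(B)=\tau(1_B(H)P_{\rm sing})$, where $P_{\rm sing}$ projects onto the singular subspace of $H$. For almost every $E$ with $N_s'(E)=0$, and all test functions with $h(1)=0$,*
$$\frac{\operatorname{tr}h(\chi_LP\chi_L)}{L^{d-1}\log L}\to\Sigma_E\,I(h)\quad\text{in }L^1(\Omega).$$

Since $I(s_\alpha)=\frac\pi{12}(1+\alpha^{-1})$, this gives the coefficient for all Rényi entropies. It is positive exactly when the Drude weight
$$\int|v|^2\nu_E(dv)=\frac d{dE}\tau(|V|^2P)$$
is positive. This answers the question of [MPS] at almost every energy.

Exceptional energies cannot be avoided. The random dimer model has pure point spectrum, so $V=0$ by [Si3], yet its entropy grows at least logarithmically at the critical energies [MPS].

**Theorem 2 (one dimension).** *Let $(H\psi)(x)=\psi(x+1)+\psi(x-1)+U(\theta_x\omega)\psi(x)$ on $\ell^2(\mathbb Z)$, with $U$ real, bounded and measurable. Let $\gamma$ be the Lyapunov exponent. For almost every $E$, the entropies of $\{1,\dots,L\}$ satisfy*
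$$\frac{S_\alpha(L)}{\log L}\longrightarrow\begin{cases}\frac16(1+\alpha^{-1}),&\gamma(E)=0,\\[2pt] 0,&\gamma(E)>0,\end{cases}\qquad\text{in }L^1(\Omega).$$
*In particular, consider the Aubry–André potential $2\lambda\cos2\pi(\omega+\beta x)$ with $|\lambda|<1$ and any irrational $\beta$. Then $S_1(L)/\log L\to\frac13$ in $L^1(d\omega)$ for almost every filling $N(E)\in(0,1)$.*

**Theorem 3 (Anderson model).** *Let $H$ be the adjacency operator of $\mathbb Z^d$, $d\ge1$, plus a bounded i.i.d. potential whose law is not a point mass. Then $V=0$. Consequently*
$$\mathbb E\big\||X|e^{-itH}\delta_0\big\|^2=o(t^2),$$
*and for almost every $E$ we have $\mathbb E S_\alpha(L)=o(L^{d-1}\log L)$ for all $\alpha>0$.*

No localisation is assumed, so the conjectured metallic phase is included. We do not prove the stronger predicted bound $O(L^{d-1})$.

As a by-product we obtain the multidimensional periodic case, which was left open in [PfS].

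**Theorem 4 (periodic media).** *Let the lattice or continuum operator be $\mathbb Z^d$-periodic, with band functions $\lambda_1(k)\le\lambda_2(k)\le\cdots$ on $\mathbb R^d/2\pi\mathbb Z^d$. Then (1) holds with*
$$\Sigma_E=\frac1{(2\pi)^d}\sum_j\int_{\partial\Lambda}\int_{\{\lambda_j=E\}}\frac{|n\cdot\nabla\lambda_j|}{|\nabla\lambda_j|}\,dS\,d\sigma\tag{2}$$
*for almost every $E$. It also holds for every $E$ such that $\lambda_j(k)$ is simple and $\nabla\lambda_j(k)\neq0$ whenever $\lambda_j(k)=E$.*

## 3. The velocity and regular energies

**Lemma 1.** *There are commuting self-adjoint $V_1,\dots,V_d\in\mathcal M$, commuting with $H$, such that $\|V_j^T-V_j\|_\tau\to0$ as $T\to\pm\infty$. Along some sequence $T\to\infty$, almost surely,*
$$V_j^{\pm T}\to V_j,\qquad f(X_j(T)/T)\to f(V_j)\quad\text{strongly, for all }f\in C_b(\mathbb R).\tag{3}$$

*Proof.* The maps $A\mapsto A(t)$ form a continuous unitary group for $\|\cdot\|_\tau$, and $\|\dot X_j\|_\tau<\infty$. By the mean ergodic theorem, $V_j^T$ has the same invariant limit as $T\to+\infty$ and as $T\to-\infty$.

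Along a subsequence, all $V_j^{\pm T}\iota_x$ converge almost surely. Since $\|V_j^T\|\le\|\dot X_j\|$, we get strong convergence to a self-adjoint $V_j\in\mathcal M$. By invariance it commutes with $H$.

On finitely supported vectors, $X_j(T)/T=X_j/T+V_j^T\to V_j$. This implies strong resolvent convergence, and hence (3).

Finally, $[X_j(T),X_l(T)]=0$ on rapidly decreasing vectors, which $e^{itH}$ preserves. Therefore
$$[V_j^T,V_l^T]=T^{-1}\big([X_l,V_j^T]-[X_j,V_l^T]\big).$$
The $(x,y)$ block of the right side is $O(|x-y|/T)$, so $[V_j,V_l]=0$. ∎

**Proof of Theorem 1(a).** For $g\in C(\mathbb B)$, consider the measure $m_g(B)=\tau(g(V)1_B(H))$ on $(-\infty,0)$. It satisfies $|m_g|\le\|g\|_\infty\,dN$. It is locally finite because $P\le H^2/E^2$.

By Lebesgue's differentiation theorem, for almost every $E$,
$$\eta^{-1}\int f\Big(\frac{\lambda-E}\eta\Big)\,m_g(d\lambda)\to m_g'(E)\int f\qquad(f\in C_c(\mathbb R)),$$
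simultaneously for $g$ in a countable dense set containing $1$. By the bound on $|m_g|$, the limit exists for all $g$ and defines a positive functional $\nu_E$. Uniform approximation of $b$ by sums of products $f(e)g(v)$ gives (R1).

Next, $\mu_T(B)=\sum_j\|(V_j^T-V_j)1_B(H)\|_\tau^2$ is a finite measure, and $\int\mu_T'\le\mu_T(\mathbb R)\to0$. Hence $\inf_{T\in\mathbb N}\mu_T'(E)=0$ almost everywhere, which gives (R2). ∎

For part (c) we note that almost every $E$ with $N_s'(E)=0$ also satisfies

**(R3)** For each $b\in\mathcal C$, the random variable $\eta^{-1}\operatorname{tr}b(H_\eta,V)(0,0)$ converges in $L^1(\Omega)$.

As above, it suffices to treat $b=f(e)g(v)$ for countably many $g$. Decompose the random measure $B\mapsto\operatorname{tr}(g(V)1_B(H))(0,0)$. The expected variation of its singular part is at most $\|g\|_\infty N_s$, so this part contributes $o(1)$ in $L^1(\Omega)$. The density of its absolutely continuous part is a locally integrable $L^1(\Omega)$-valued function of energy. Lebesgue's theorem for Bochner integrals then gives (R3).

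The next lemma reduces Theorem 4 to Theorem 1. The identification of $V$ in its proof is classical [AK].

**Lemma 2.** *In the periodic case, (2) holds for almost every $E$. Every $E$ satisfying the nondegeneracy condition of Theorem 4 is regular and satisfies (2).*

*Proof.* The Bloch fibres $H(k)$ depend smoothly on $k$. We have $\tau(A)=(2\pi)^{-d}\int\operatorname{tr}A(k)\,dk$ and $\dot X(k)=\nabla H(k)$. Time averaging gives $V(k)=\sum_\lambda p_\lambda\nabla H(k)p_\lambda$, where the $p_\lambda$ are the eigenprojections of $H(k)$.

The $\lambda_j$ are Lipschitz, so all are differentiable at almost every $k$. The eigenvalues of $p_\lambda\partial_lH(k)p_\lambda$, in increasing order, are the right partial derivatives of the $\lambda_j$ that equal $\lambda$ at $k$. In decreasing order they are the left derivatives. So at points of differentiability they coincide, and $V(k)=\nabla\lambda_j(k)$ on the eigenspace of $\lambda_j(k)$. The coarea formula gives (2) for almost every $E$.

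Now assume nondegeneracy. By compactness, the eigenvalues near $E$ are simple, non-critical, and separated from the rest of the spectrum of $H(k)$ by a uniform gap $\delta$. Their level sets vary smoothly, so the coarea formula gives (R1) and (2). For these eigenvalues $\|(V_l^T-V_l)(k)p_\lambda\|\le2\|\dot X_l\|/(\delta T)$, which gives (R2). ∎

## 4. A Schatten bound

In Sections 4–6, $E$ is regular, $\nu=\nu_E$ and $\eta_0=\min(1,|E|/4)$. Constants do not depend on $L$ or $\eta$. By (R1),
$$\tau\big(1_{[E-\eta,E+\eta]}(H)\big)\le C\eta\qquad(0<\eta\le2\eta_0).\tag{4}$$
Since $\partial\Lambda$ is Lipschitz,
$$\#\{x\in\mathbb Z^d:\rho(x)\le s\}\le Cs(L+s)^{d-1}\qquad(s\ge1).\tag{5}$$
The block $[\chi,H](x,y)$ vanishes if $\rho(x)>|x-y|+\sqrt d$. Hence, for $0<q\le1$,
$$\sum_{x,y}\operatorname*{ess\,sup}\|[\chi,H](x,y)\|_q^q\le C_qL^{d-1}.\tag{6}$$

**Proposition 3.** *Let $K=P\chi(1-P)$. For $0<q\le1$ and $L\ge2$,*
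$$\mathbb E\|K\|_q^q\le C_qL^{d-1}\log L.$$

*Proof.* As in [MPS, MZ], we recover $K$ from the commutator $[\chi,H]$. Let $D=|H-E|$. Then $DK+KD=P[\chi,H](1-P)$, so
$$K=e^{-t_*D}Ke^{-t_*D}+P\int_0^{t_*}M_t\,dt\,(1-P),\qquad M_t=e^{-tD}[\chi,H]e^{-tD}.$$
Take $t_*$ to be a power of $2$ in $[L^{2/q},2L^{2/q}]$.

By (4), for $s\geq1$,
$$\mathbb E\|e^{-sD}\iota_x\|^2\le\tau\big(e^{-2sD}1_{\{D\le\eta_0\}}\big)+e^{-2s\eta_0}\le C/s.\tag{7}$$
Expand $[\chi,H]$ in blocks. Then (6), (7) and Hölder's inequality give
$$\mathbb E\|M_s\|_q^q\le Cs^{-q}L^{d-1}.$$

For $t\in[2s,4s]$ we have
$$e^{-tD}=\sum_{l\ge0}\Big(\frac{3s-t}s\Big)^lB_l\,e^{-sD},\qquad B_l=\frac{(sD)^l}{l!}e^{-2sD},\qquad\|B_l\|\le2^{-l}.$$
Thus $\int_{2s}^{4s}M_t\,dt=\sum_{l,l'}c_{ll'}B_lM_sB_{l'}$ with $|c_{ll'}|\le2s$. It follows that
$$\mathbb E\Big\|\int_{2s}^{4s}M_t\,dt\Big\|_q^q\le CL^{d-1}.$$
The same bound holds for $\int_0^2M_t\,dt$, by (6) and the power series of $e^{-tD}$. There are $O(\log L)$ pieces in total.

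For the remaining term, write $P=(PH^{-1})H$, where $\|PH^{-1}\|\le|E|^{-1}$. Then
$$\|e^{-t_*D}Ke^{-t_*D}\|_q^q\le|E|^{-q}\sum_{x:\chi(x)\ne0}\ \sum_y\|e^{-t_*D}\iota_y\|^q\,\|H(y,x)\|_q^q .$$
By (7), its expectation is at most $CL^dt_*^{-q/2}\le CL^{d-1}$. ∎

## 5. Averaging at the Fermi energy

Let $\mathcal K$ be the Hilbert space of random Hilbert–Schmidt operators $\xi:\mathfrak h\to\mathcal H$, with $\|\xi\|^2=\mathbb E\|\xi\|_2^2$. Operators on $\mathcal H$ act on $\mathcal K$ by composition. Put
$$\|A\|_{\tau,\eta}=\eta^{-1/2}\|A\|_\tau,\qquad J_\eta b=\eta^{-1/2}\,b(H_\eta,V)\,\iota_0\in\mathcal K\quad(b\in\mathcal C).$$
Let $\mathcal G=L^2(de\,\nu(dv))$. By (R1), $\langle J_\eta a,J_\eta b\rangle\to\langle a,b\rangle_{\mathcal G}$ as $\eta\to0$.

Let $\mathsf S=i\partial_e$ on $\mathcal G$. For $k\in\mathbb R^d$ put
$$b_k(e,v)=(e^{ik\cdot v\mathsf S}b)(e,v)=b(e-k\cdot v,v).$$
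The next lemma says that the pair $(H_\eta,\eta X)$ converges to $(e,v\mathsf S)$. It is a rigorous form of Swingle's picture [Sw] of a Fermi surface as a family of one-dimensional chiral modes.

**Lemma 4 (averaging).** *For $b\in\mathcal C$ and $k\in\mathbb R^d$, $\ \|e^{i\eta k\cdot X}J_\eta b-J_\eta b_k\|\to0$ as $\eta\to0$.*

*Proof.* The automorphism $\Gamma(A)=e^{i\eta k\cdot X}Ae^{-i\eta k\cdot X}$ of $\mathcal M$ preserves $\|\cdot\|_\tau$. Since $X\iota_0=0$, the claim is equivalent to
$$\big\|\Gamma(b(H_\eta,V))-b_k(H_\eta,V)\big\|_{\tau,\eta}\to0.\tag{8}$$
Fix $R_0$ and consider $b$ supported in $|e|<R_0$. Let $R=R_0+\max_{v\in\mathbb B}|k\cdot v|$ and $\Pi=1_{[-R,R]}(H_\eta)$. Then $\|\Pi\|_{\tau,\eta}=O(1)$. By (R2), the numbers
$$\varepsilon_T=\limsup_{\eta\to0}\sum_j\|(V_j^T-V_j)\Pi\|_{\tau,\eta}$$
satisfy $\inf_T\varepsilon_T=0$.

*Step 1: replacing the velocity by its mean.* The bounded self-adjoint operators
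$$Y_j=\frac1T\int_0^T(T-t)\dot X_j(t)\,dt\in\mathcal M$$
satisfy $\dot X_j-V_j^T=i[Y_j,H]$. Put $W=e^{i\eta k\cdot Y}$. For fixed $T$ we have, in operator norm, $W=1+O(\eta)$ and $\Gamma(H)=H-\eta k\cdot\dot X+O(\eta^2)$. Hence
$$W\,\Gamma(H_\eta)\,W^*=H_\eta-k\cdot V^T+O(\eta).$$
Let $\widehat H=H_\eta-k\cdot V$, which commutes with $\Pi$. Duhamel's formula gives
$$\limsup_{\eta\to0}\big\|(e^{it\Gamma(H_\eta)}-e^{it\widehat H})\Pi\big\|_{\tau,\eta}\le|t||k|\,\varepsilon_T .$$
The left side does not depend on $T$, so it is zero.

*Step 2: $b=f(e)$ with $f\in C_c^\infty(-R_0,R_0)$.* We have $f(\widehat H)\Pi=f(\widehat H)$. By Step 1, Fourier inversion and dominated convergence,
$$\|f(\Gamma(H_\eta))\Pi-f(\widehat H)\|_{\tau,\eta}\to0 .$$
By (R1), both $\|f(\widehat H)\|_{\tau,\eta}^2$ and $\|f(\Gamma(H_\eta))\|_{\tau,\eta}^2=\|f(H_\eta)\|_{\tau,\eta}^2$ tend to $\nu(\mathbb B)\int|f|^2$. By Pythagoras, $\|f(\Gamma(H_\eta))(1-\Pi)\|_{\tau,\eta}\to0$. This proves (8) for $f$.

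*Step 3: general $b$.* Suppose (8) holds for $b$. Write $B=b(H_\eta,V)$ and $B_k=b_k(H_\eta,V)$. Then
$$\begin{aligned}\Gamma(V_jB)-V_jB_k={}&\Gamma\big((V_j-V_j^T)B\big)+\big(\Gamma(V_j^T)-V_j^T\big)\Gamma(B)\\&+V_j^T\big(\Gamma(B)-B_k\big)+(V_j^T-V_j)B_k .\end{aligned}$$
For fixed $T$, $\Gamma(V_j^T)\to V_j^T$ in norm, because $\Gamma(H)\to H$ and $\Gamma(\dot X_j)\to\dot X_j$ in norm. So the two middle terms tend to zero in $\|\cdot\|_{\tau,\eta}$. Since $B=\Pi B$ and $B_k=\Pi B_k$, the outer terms contribute at most $2\|b\|_\infty\varepsilon_T$ in the limit. Hence (8) holds for $v_jb$.

By induction, (8) holds for $f(e)$ times any polynomial in $v$. Uniform approximation, together with $\|\Pi\|_{\tau,\eta}=O(1)$, completes the proof. ∎

Along a sequence $\eta\to0$, write $\xi_\eta\rightsquigarrow b$ for $\xi_\eta\in\mathcal K$ and $b\in\mathcal G$ if
$$\|\xi_\eta\|\to\|b\|\quad\text{and}\quad\langle J_\eta a,\xi_\eta\rangle\to\langle a,b\rangle\ \text{ for all }a\in\mathcal C .$$
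Then $\|\xi_\eta-J_\eta a\|\to\|b-a\|$ for all $a\in\mathcal C$. Since $\mathcal C$ is dense, inner products of two such sequences converge, and $\rightsquigarrow$ is linear.

For uniformly bounded $A_\eta$, write $A_\eta\rightsquigarrow A$ if $A_\eta J_\eta b\rightsquigarrow Ab$ for all $b\in\mathcal C$. By approximation, $\xi_\eta\rightsquigarrow b$ then implies $A_\eta\xi_\eta\rightsquigarrow Ab$. So this convergence respects sums and products. Clearly $f(H_\eta)\rightsquigarrow f(e)$ for $f\in C_b(\mathbb R)$.

**Lemma 5 (half-spaces).** *Let $|n|=1$ and $r\ne0$. Let $\chi_\eta=\bigoplus_z\chi_\eta(z)$ be orthogonal projections. Suppose that for all compact sets $K_1\subset\{n\cdot y<r\}$ and $K_0\subset\{n\cdot y>r\}$, eventually $\chi_\eta(z)=1$ for $\eta z\in K_1$ and $\chi_\eta(z)=0$ for $\eta z\in K_0$. Then*
$$\chi_\eta\rightsquigarrow Q_{n,r}:=1_{\{(n\cdot v)\mathsf S<r\}}.$$

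*Proof.* Let $\mu_\eta$ be the spectral measure of $\eta X$ in the vector $J_\eta b$. Let $\mu$ be that of $v\mathsf S$ in $b$. By Lemma 4 their Fourier transforms converge pointwise, so $\mu_\eta\to\mu$ weakly. Also $\mu\{n\cdot y=r\}=0$, because $\mathsf S$ has no eigenvalues and $r\neq0$.

Hence $\langle J_\eta b,1_{\{n\cdot\eta X<r\}}J_\eta b\rangle\to\langle b,Q_{n,r}b\rangle$. These operators are projections, so polarisation gives $1_{\{n\cdot\eta X<r\}}\rightsquigarrow Q_{n,r}$. Finally, for each $\delta>0$,
$$\limsup\big\|(\chi_\eta-1_{\{n\cdot\eta X<r\}})J_\eta b\big\|^2\le\mu\big(\{|y|\ge1/\delta\}\cup\{|n\cdot y-r|\le\delta\}\big).$$
The right side tends to $0$ with $\delta$. ∎

**Lemma 6 (decay).** *For $f\in C_c^\infty(-2,2)$, $l\in\mathbb N$, $R\geq0$ and $\eta\le\eta_0$,*
$$\|1_{\{|\eta X|\ge R\}}J_\eta f\|\le C_{f,l}(1+R)^{-l}.$$

*Proof.* Let $\partial A=[\eta X_j,A]$. The short-range condition gives $\|\partial^pH_\eta\|\le C_p$ for $p\ge1$. Duhamel's formula gives $\|\partial^pe^{itH_\eta}\|\le C_p(1+|t|)^p$, and therefore $\|\partial^pf(H_\eta)\|\le C_{f,p}$.

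Write $f=f\tilde f^{\,l}$, with $\tilde f\in C_c^\infty(-2,2)$ equal to $1$ on $\operatorname{supp}f$. In the Leibniz expansion of $\partial^lf(H_\eta)$, each term contains an undifferentiated factor. By (4), that factor is bounded in $\|\cdot\|_{\tau,\eta}$. Thus
$$\|(\eta X_j)^lJ_\eta f\|=\|\partial^lf(H_\eta)\|_{\tau,\eta}\le C.$$
Together with $\|J_\eta f\|\le C$, this proves the claim. ∎

## 6. Proof of Theorem 1(b), (c)

### Summing over the boundary layer

For $1/L\le\eta\le1$ and $R\ge0$, a dyadic decomposition and (5) give
$$\eta\sum_{x:\ \eta\rho(x)\ge R}(1+\eta\rho(x))^{-d-1}\le\frac{CL^{d-1}}{1+R}.\tag{9}$$

Consider a sequence with $\eta\to0$ and $\eta L\to\infty$. Say that sites $x=x_L$ **have type** $(n,r)$, with $r\neq0$, if the sets $\eta(L\Lambda-x)$ eventually contain each compact subset of $\{n\cdot y<r\}$ and avoid each compact subset of $\{n\cdot y>r\}$. In that case $\liminf\eta\rho(x)\ge|r|$, and Lemma 5 applies to the translated cutoffs $\chi^{(x)}=\bigoplus_z\chi(x+z)$.

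**Lemma 7.** *Suppose that $|z_L(x)|\le C(1+\eta\rho(x))^{-d-1}$, and that $z_L(x_L)\to z(n,r)$ whenever $x_L$ has type $(n,r)$. Then*
$$\eta L^{1-d}\sum_xz_L(x)\to\int_{\partial\Lambda}\int_{\mathbb R}z(n,r)\,dr\,d\sigma .$$

*Proof.* The left side equals $\eta L\int z_L(\lfloor Lu\rfloor)\,du$. By (9), the complement of any fixed neighbourhood of $\partial\Lambda$ contributes $o(1)$. Using a partition of unity, we may therefore insert a continuous weight compactly supported in a chart where, after a rotation, $\Lambda=\{u_d<\phi(u')\}$ with $\phi$ Lipschitz.

Substitute $u_d=\phi(u')-t/(\eta L)$, so that $\eta L\,du=du'\,dt$. On the support of the weight, the integrand is bounded by $C(1+|t|)^{-d-1}$.

Suppose that $\phi$ is differentiable at $u'$ and $t\ne0$. Then $\lfloor Lu\rfloor$ has type $(n,t/w)$, where $n$ is the normal at $(u',\phi(u'))$ and $w=(1+|\nabla\phi(u')|^2)^{1/2}$. Apply dominated convergence, noting that $du'\,dt=d\sigma\,dr$ for $r=t/w$. ∎

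### One energy scale

Fix a smooth $F:\mathbb R\to[0,1]$ with $F=1$ on $(-\infty,-1]$ and $F=0$ on $[1,\infty)$. Put $G(e)=eF'(e)$. Fix a real $g\in C_c^\infty(-2,2)$ with $g=1$ on $[-1,1]$. Write $F_\eta=F(H_\eta)$, and similarly $G_\eta$ and $g_\eta$.

For $m\ge2$ and $\eta\le\eta_0$, define
$$\Phi(\eta)=\operatorname{tr}\big[(\chi F_\eta\chi)^m-\chi F_\eta^m\chi\big].$$
The operator $\chi1_{\{H\le E/2\}}$ is Hilbert–Schmidt, so we may differentiate under the trace. Using $G=Gg$ and cyclicity, we get
$$-\eta\Phi'(\eta)=m\Psi(\eta),\qquad\Psi(\eta)=\operatorname{tr}\big[g_\eta\,A_\eta(\chi)\,G_\eta\big],\tag{10}$$
where
$$A_\eta(\chi)=(\chi F_\eta\chi)^{m-1}-F_\eta^{m-1}\chi .$$

**Proposition 8.** *For $1/L\le\eta\le\eta_0$ we have $\mathbb E|\Psi(\eta)|\le CL^{d-1}$. If $\eta\to0$ and $\eta L\to\infty$, then*
$$L^{1-d}\,\mathbb E\Psi(\eta)\to c_m\Sigma_E,$$
*where $c_m$ depends only on $m$, $F$ and $g$. Under (R3), also $L^{1-d}\,\mathbb E|\Psi-\mathbb E\Psi|\to0$.*

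*Proof.* Sum the diagonal blocks and use covariance:
$$\Psi(\eta)=\eta\sum_xZ_x\circ\theta_x,\qquad Z_x=\operatorname{tr}_{\mathfrak h}\big[(J_\eta g)^*A_\eta(\chi^{(x)})J_\eta G\big].$$

*The bound.* On the ball $|z|<\rho(x)-\sqrt d$, the cutoff $\chi^{(x)}$ is identically $0$ or identically $1$. In the first case use
$$\|A_\eta(\chi^{(x)})J_\eta G\|\le2\|\chi^{(x)}J_\eta G\|.$$
In the second case replace each $\chi^{(x)}$ by $1$, starting from the right. Since $A_\eta(1)=0$,
$$\|A_\eta(\chi^{(x)})J_\eta G\|\le2\sum_{l=0}^{m-1}\|(1-\chi^{(x)})J_\eta(F^lG)\|.$$
Lemma 6 now gives
$$\mathbb E|Z_x|\le C(1+\eta\rho(x))^{-d-1}.\tag{11}$$
With (9), this proves the first claim.

*The limit.* Put $A(Q)=(QFQ)^{m-1}-F^{m-1}Q$, where $F$ acts by multiplication. If $x$ has type $(n,r)$, Lemma 5 gives
$$\mathbb EZ_x\to z(n,r)=\int\big\langle g,\,A(1_{\{(n\cdot v)\mathsf S<r\}})\,G\big\rangle_{L^2(\mathbb R)}\,\nu(dv).$$
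Define
$$c^\pm=\int_{\mathbb R}\big\langle g,\,A(1_{\{\pm\mathsf S<r\}})\,G\big\rangle_{L^2(\mathbb R)}\,dr .$$
These integrals converge absolutely by the same two estimates, since the functions $F^lG$ are Schwartz. Velocities with $n\cdot v=0$ contribute nothing, because $A(0)=A(1)=0$. Rescaling $r$ gives
$$\int z(n,r)\,dr=\int\big[c^+(n\cdot v)_++c^-(n\cdot v)_-\big]\,\nu(dv).$$
By the divergence theorem, $\int_{\partial\Lambda}(n\cdot v)_\pm\,d\sigma=\frac12\int_{\partial\Lambda}|n\cdot v|\,d\sigma$. Lemma 7 gives the limit, with $c_m=(c^++c^-)/2$.

*Fluctuations.* Assume (R3). For $a,b\in\mathcal C$, the variable $\operatorname{tr}[(J_\eta a)^*J_\eta b]$ converges in $L^1(\Omega)$. By approximation and Cauchy–Schwarz, so does $\operatorname{tr}[\xi_\eta^*\xi_\eta']$ whenever $\xi_\eta\rightsquigarrow a$ and $\xi'_\eta\rightsquigarrow b$ with $a,b\in\mathcal G$. The limit depends only on $a$ and $b$.

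So, along sites of type $(n,r)$, $Z_x$ converges in $L^1$ to some $Z_{n,r}$. By (11), $\mathbb E|Z_{n,r}|\le C(1+|r|)^{-d-1}$.

Fix a cube $\square\subset\mathbb Z^d$ and put
$$z_L(x)=\mathbb E\Big|\frac1{|\square|}\sum_{a\in\square}\big(Z_{x+a}\circ\theta_a-\mathbb EZ_{x+a}\big)\Big|.$$
Then $\mathbb E|\Psi-\mathbb E\Psi|\le\eta\sum_xz_L(x)$. The sites $x+a$ have the same type as $x$, so Lemma 7 gives
$$\limsup L^{1-d}\,\mathbb E|\Psi-\mathbb E\Psi|\le\int_{\partial\Lambda}\int_{\mathbb R}\mathbb E\Big|\frac1{|\square|}\sum_{a\in\square}Z_{n,r}\circ\theta_a-\mathbb EZ_{n,r}\Big|\,dr\,d\sigma .$$
As the cube grows, the right side tends to zero by the ergodic theorem and dominated convergence. ∎

### Polynomials

Let $B=\chi P\chi$. We first estimate $\Phi$ at the two ends of the range $1/L\le\eta\le\eta_0$.

At $\eta=1/L$, both $F_\eta-P$ and $F_\eta^m-P$ are functions of $H$ bounded in modulus by $1_{[-1,1]}(H_\eta)$. So (4) gives
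$$\mathbb E\big|\Phi(1/L)-\operatorname{tr}(B^m-B)\big|\le CL^{d-1}.$$

At $\eta=\eta_0$, the operator $F_{\eta_0}$ is a fixed smooth function of the bounded operator $H$. Duhamel's formula and (6) give $\|[\chi,F_{\eta_0}]\|_1\le C\|[\chi,H]\|_1\le CL^{d-1}$. Hence $|\Phi(\eta_0)|\le CL^{d-1}$.

Now integrate (10), with $\eta=L^{-u}$:
$$\operatorname{tr}(B^m-B)=m\log L\int_{u_0}^1\Psi(L^{-u})\,du+O_{L^1(\Omega)}(L^{d-1}),\qquad u_0=\frac{\log(1/\eta_0)}{\log L}.$$
For each fixed $u\in(0,1)$ we have $\eta\to0$ and $\eta L\to\infty$. Proposition 8 and dominated convergence give
$$\frac{\mathbb E\operatorname{tr}(B^m-B)}{L^{d-1}\log L}\to mc_m\Sigma_E .\tag{12}$$
Under (R3), the same limit holds in $L^1(\Omega)$ without the expectation.

The constant $c_m$ does not depend on the operator or the dimension, so one example determines it. Take $-d^2/dx^2$ with Fermi energy $1$ and $\Lambda=(0,1)$. By Lemma 2, this energy is regular and $\Sigma_E=2/\pi$. For this example, the Landau–Widom theorem ([LW]; see [PfS, (1.3)]) states that
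$$\operatorname{tr}h(B)=\frac{\log L}{\pi^2}\int_0^1\frac{h(t)}{t(1-t)}\,dt+o(\log L)$$
for polynomials with $h(0)=h(1)=0$. Comparison with (12) gives $mc_m=I(t^m-t)$.

The polynomials $t^m-t$ span all polynomials vanishing at $0$ and $1$. So (b) and (c) hold for these.

### General test functions

We close the asymptotics as in [PfS]. By (5), $\mathbb E\operatorname{tr}B=N(E)|\Lambda|L^d+O(L^{d-1})$. We may therefore assume that $h$ is real and $h(1)=0$. Put
$$w(t)=t(1-t),\qquad \mathcal T_L(h)=\frac{\operatorname{tr}h(B)}{L^{d-1}\log L},$$
and choose $q\in(0,\frac12]$ with $|h|\le Cw^{2q}$.

The operators $B$ and $P\chi P$ have the same nonzero eigenvalues, and $w(P\chi P)=KK^*$. Hence $\operatorname{tr}w(B)^q=\|K\|_{2q}^{2q}$. By Proposition 3, uniformly in $L$,
$$\mathbb E\big|\mathcal T_L(h1_{\{w<\delta\}})\big|+\big|I(h1_{\{w<\delta\}})\big|\le C\delta^q .$$

The function $h1_{\{w\ge\delta\}}/w$ is Riemann integrable. It therefore lies between polynomials $p_-\le p_+$ with $\int_0^1(p_+-p_-)<\delta$. Then
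$$\mathcal T_L(wp_-)\le\mathcal T_L(h1_{\{w\ge\delta\}})\le\mathcal T_L(wp_+).$$
Let $L\to\infty$ and then $\delta\to0$. This proves (b). Under (R3) the polynomial bounds converge in $L^1(\Omega)$, so the same argument proves (c). ∎

Theorem 4 follows from Theorem 1 and Lemma 2.

## 7. Proof of Theorem 2

Let $m_+$ and $m_-$ be the boundary values at $E+i0$ of the diagonal Green functions of $H|_{[1,\infty)}$ at site $1$ and of $H|_{(-\infty,0]}$ at site $0$. Let $R$ be the block of $(H-E-i0)^{-1}$ on the sites $\{0,1\}$. Then $\varrho=\pi^{-1}\operatorname{Im}R$ is the density of the $2\times2$ spectral measure on these sites.

We use the following facts from Ishii–Pastur–Kotani theory [Si2, Ko, Da]. They hold for almost every $(E,\omega)$.

* If $\gamma(E)>0$, then $\varrho=0$.
* If $\gamma(E)=0$, then $0<\operatorname{Im}m_\pm<\infty$ and $m_+\overline{m_-}=1$. Moreover $N'(E)=\mathbb E\varrho_{00}$, which means $N_s'(E)=0$.

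When $\gamma(E)=0$, the Schur complement formula gives $R^{-1}=\begin{pmatrix}1/m_-&1\\1&1/m_+\end{pmatrix}$. Writing $\vartheta=\arg m_+=\arg m_-$, we obtain
$$\pi^2\det\varrho=\frac{\operatorname{Im}m_+\operatorname{Im}m_-}{|1-m_+m_-|^2}=\frac{\sin^2\vartheta}{|1-e^{2i\vartheta}|^2}=\frac14 .\tag{13}$$

We claim that, for almost every $E$,
$$\int|v|\,\nu_E(dv)=4\pi\,\mathbb E\det\varrho .\tag{14}$$
Let $\chi=1_{\{X\le0\}}$. Take a real $f\in C_c^\infty(-2,2)$ with $\int f^2=1$, and put $f_1(e)=ef(e)$. Define
$$C_\eta=f(H_\eta)[H_\eta,\chi]f(H_\eta)=f_1(H_\eta)\chi f(H_\eta)-f(H_\eta)\chi f_1(H_\eta).$$
We compute $\lim\mathbb E\|C_\eta\|_2^2$ in two ways.

*First computation.* We have $[H,\chi]=|\delta_1\rangle\langle\delta_0|-|\delta_0\rangle\langle\delta_1|$. Therefore $\|C_\eta\|_2^2=2\det M_\eta$, where $M_\eta$ is the real symmetric block of $\eta^{-1}f^2(H_\eta)$ on $\{0,1\}$. By Lebesgue differentiation and Fubini, for almost every $E$ we have $M_\eta\to\varrho$ almost surely. The operators $C_\eta$ have rank at most two and are uniformly bounded. Dominated convergence gives the limit $2\,\mathbb E\det\varrho$.

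*Second computation.* By covariance,
$$\mathbb E\|C_\eta\|_2^2=\eta\sum_x\big\|f_1(H_\eta)\chi^{(x)}J_\eta f-f(H_\eta)\chi^{(x)}J_\eta f_1\big\|^2,\qquad\chi^{(x)}=1_{\{X\le-x\}} .$$
The summand vanishes if $\chi^{(x)}$ is replaced by $0$ or by $1$. By Lemma 6 it is therefore $O((1+\eta|x|)^{-2})$. Lemma 5 and dominated convergence give the limit
$$\iint\big\|f\,[e,1_{\{v\mathsf S<r\}}]\,f\big\|_{L^2(\mathbb R)}^2\,dr\,\nu_E(dv),$$
where the last $f$ is regarded as a vector. The commutator $[e,1_{\{\mathsf S<s\}}]$ has kernel $\frac i{2\pi}\exp(-is(e-e'))$. Substituting $r=vs$ and using Plancherel, the $r$-integral equals $|v|/(2\pi)$. This proves (14).

For $\Lambda=(0,1)$, (13) and (14) give $\Sigma_E=2/\pi$ if $\gamma(E)=0$, and $\Sigma_E=0$ otherwise. In the first case apply Theorem 1(c). In the second apply Theorem 1(b) and use $S_\alpha\ge0$.

For the Aubry–André model with $|\lambda|<1$, $\gamma$ vanishes on the spectrum [BJ], and $N$ is absolutely continuous [AD]. Since $N$ maps the spectrum onto $[0,1]$ and null sets to null sets, the result holds for almost every filling. ∎

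## 8. Proof of Theorem 3

We change the potential at one site and compare the two operators on a cyclic subspace, in the spirit of Jakšić–Last [JL]. The main point is that $V$ is the same in the far past and the far future, so it commutes with the scattering operator.

Resample the potential at the origin independently. The new configuration has the same law. Conditionally on the old one, it differs from it with positive probability. Hence, for almost every $H$, there is
$$H'=H+\kappa|\delta_0\rangle\langle\delta_0|,\qquad\kappa\ne0,$$
such that (3) and the commutation statements of Lemma 1 hold for both operators. Fix $j$, and let $V$ and $V'$ now denote their $j$-th asymptotic velocities.

Let $\mathcal Z$ be the cyclic subspace of $\delta_0$, and $Q$ the projection onto it. This subspace is the same for $H$ and $H'$, it reduces both, and $H=H'$ on $\mathcal Z^\perp$. We show that $V\delta_0=0$.

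**Step 1: time reversal.** Complex conjugation commutes with $H$ and transforms $V^T$ into $-V^{-T}$. So $V$ has purely imaginary matrix elements. For a real bounded Borel function $f$, the self-adjoint operator $f(H)V$ therefore has zero diagonal. Since $V$ commutes with $H$, this gives
$$V\mathcal Z\subset\mathcal Z^\perp.\tag{15}$$

**Step 2: the absolutely continuous part.** We use the scattering theory of rank-one perturbations [Y, Ch. 6]. The wave operators
$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH'}e^{-itH}P_{\rm ac}$$
exist and are complete. The operator $S=W_+^*W_-$ is unitary on $\mathcal H_{\rm ac}(H)$ and equals $1$ on $\mathcal Z^\perp\cap\mathcal H_{\rm ac}$. On $\mathcal Z\cap\mathcal H_{\rm ac}$ it acts, in the spectral representation, as multiplication by
$$\frac{1+\kappa\overline{m(\lambda)}}{1+\kappa m(\lambda)},\qquad m(\lambda)=\langle\delta_0,(H-\lambda-i0)^{-1}\delta_0\rangle .$$
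This factor differs from $1$ wherever $\operatorname{Im}m>0$. So $(S-1)(\mathcal Z\cap\mathcal H_{\rm ac})$ is dense in $\mathcal Z\cap\mathcal H_{\rm ac}$.

The operators $H$ and $H'$ have the same $\dot X_j$. For $\psi\in\mathcal H_{\rm ac}$ we have $e^{-itH'}W_\pm\psi-e^{-itH}\psi\to0$ as $t\to\pm\infty$. Average the expectation of $\dot X_j$ over time in each direction. By (3),
$$W_+^*V'W_+=VP_{\rm ac}=W_-^*V'W_- .$$
Since $W_-=W_+S$, it follows that $S$ commutes with $V$ on $\mathcal H_{\rm ac}$.

For $\psi\in\mathcal Z\cap\mathcal H_{\rm ac}$, (15) now gives $V(S-1)\psi=(S-1)V\psi=0$. By density, $V=0$ on $\mathcal Z\cap\mathcal H_{\rm ac}$.

**Step 3: the singular part.** The two dynamics agree on $\mathcal Z^\perp$. By (3),
$$\langle\psi,f(V)\psi\rangle=\langle\psi,f(V')\psi\rangle\qquad(\psi\in\mathcal Z^\perp,\ f\in C_b(\mathbb R)).$$
So $V$ and $V'$ have the same compression to $\mathcal Z^\perp$, and so do their squares. Consequently
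$$\|QV\psi\|=\|QV'\psi\|\qquad(\psi\in\mathcal Z^\perp).\tag{16}$$

By the Aronszajn–Donoghue theorem [Si4, Ch. 12], the spectral measures of $\delta_0$ for $H$ and $H'$ have mutually singular singular parts. Hence there is a Lebesgue-null Borel set $B$ such that $\phi=1_B(H)\delta_0$ is the singular component of $\delta_0$, and $1_B(H')Q=0$.

Put $\psi=V\phi$. By (15), $\psi\in\mathcal Z^\perp$, so $\psi=1_B(H)\psi=1_B(H')\psi$. Therefore
$$QV'\psi=Q1_B(H')V'\psi=0.$$
By (16), $QV\psi=0$. Thus $\|\psi\|^2=\langle\phi,QV\psi\rangle=0$.

Steps 2 and 3 give $V_j\delta_0=0$ almost surely for every $j$. By covariance the asymptotic velocity vanishes. Hence
$$t^{-2}\,\mathbb E\|X_je^{-itH}\delta_0\|^2=\|V_j^t\|_\tau^2\to0 .$$
At every regular energy, $\nu_E$ is concentrated at $v=0$, so $\Sigma_E=0$. Theorem 1 gives the entropy statement. ∎
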